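\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coroll}[theo]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theo]{Definition}
\newtheorem{example}[theo]{Example}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Existence of $0$-shifted contact structures]{Existence of $0$-Shifted Contact Structures:\\ an $h$-principle for transversely contact foliations}
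\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an existence $h$-principle for \emph{transversely contact foliations} on closed manifolds, in every codimension $2n+1\geq 3$ and for leaves of every positive dimension. These are the foliations underlying nowhere vanishing \emph{$0$-shifted contact structures}. A closed manifold carries one if and only if the normal bundle of a contact Haefliger structure is a quotient of its tangent bundle. This is the contact counterpart of Thurston's theorem on foliations of codimension greater than one. As an application, every closed manifold with $2n+1$ pointwise independent vector fields carries a Pfaff equation of constant class $2n+1$. We also determine the spheres that carry such an equation with class at most half their dimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $K\subseteq TM$ be a hyperplane distribution on an $m$-dimensional manifold, with curvature $R_K(X,Y)=[X,Y]\bmod K$. Suppose that $R_K$ has constant rank $2n$. In classical terms, $K$ is a Pfaff equation of constant class $q=2n+1$: locally $K=\ker\alpha$ with
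\begin{equation}\label{eq:class}
\alpha\wedge(d\alpha)^n\neq0,\qquad \alpha\wedge(d\alpha)^{n+1}=0 .
\end{equation}
The kernel of $R_K$ is then tangent to a foliation with leaves of dimension $k=m-q$, and $K$ descends to a contact structure on the local leaf spaces. We speak of a \emph{transversely contact foliation}.

The global leaf space is usually not a manifold, but it is a differentiable stack. Maglio, Tortorella and Vitagliano \cite{MTV} (see also \cite{Maglio}) defined $0$-shifted contact structures on differentiable stacks. Those given by a nowhere vanishing form are exactly the contact structures on such leaf stacks. The first global question about them is that of existence: \emph{which closed manifolds are atlases of $0$-shifted contact stacks of a given dimension?}

The answer is known in the extreme cases. For $k=0$ one asks for a contact structure, and Borman, Eliashberg and Murphy \cite{BEM} proved that the only obstruction is the existence of an almost contact structure. For $k=1$ one asks for an even contact structure, and the corresponding statement is due to McDuff \cite{McDuff}. For $n=0$ one asks for a foliation of codimension one, and the problem was solved by Thurston \cite{Th76}.

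For $k\geq2$ the second condition in \eqref{eq:class} is a genuine differential equation, and Bott's vanishing theorem \cite{Bott} gives obstructions that linear algebra does not detect. On \emph{open} manifolds Haefliger \cite{Hae} reduced the problem to homotopy theory, for any kind of transverse structure. On \emph{closed} manifolds Thurston \cite{Th74} did the same for foliations of codimension greater than one with no transverse structure. Other proofs were given by Eliashberg and Mishachev \cite{EM3} and by Meigniez \cite{Mei}. These proofs use arbitrary diffeomorphisms of the transversals, so they do not preserve a transverse contact structure. Homological results of Mather--Thurston type for contactomorphisms are discussed by Nariman \cite{Nar}. We are not aware of a general existence theorem on closed manifolds with $n\geq1$ and $k\geq 2$.

The purpose of this paper is to prove such a theorem. A \emph{formal structure} on $M$ is a contact Haefliger structure $\cH$, with normal bundle $\nu(\cH)$, together with a vector bundle epimorphism $TM\to\nu(\cH)$ (see Section \ref{sec:formal}). Every transversely contact foliation determines one.

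\begin{main}
Let $q=2n+1\geq3$ and let $M$ be a manifold of dimension $m>q$. Let $A\subseteq M$ be a closed subset with relatively compact complement. Every formal structure of codimension $q$ on $M$ which is a transversely contact foliation near $A$ is homotopic, relative to $A$, to a transversely contact foliation.
\end{main}

Taking $M$ closed and $A=\varnothing$, we get a necessary and sufficient homotopical condition for existence (Corollary \ref{cor:criterion}).

The outline of the proof comes from \cite{EM3}. By the wrinkling theorem we may assume that the Haefliger structure is regular except along finitely many wrinkles, and we remove these one at a time. The two folds of a wrinkle could be cancelled against each other if there were enough room in the transverse direction. We create that room by cutting the foliation along a hypersurface with boundary and regluing by a map that compresses the transversal. Cuts of this kind are the \emph{fissures} of \cite{Mei}, and the holes they leave along the boundary go back to \cite{Th74}. In the contact setting there are two difficulties.
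\begin{enumerate}
\item[(D1)] The compression must be a contactomorphism, while the transversal carries an arbitrary contact structure.
\item[(D2)] The holes must be filled by transversely contact foliations.
\end{enumerate}
For (D1) we spend one leaf direction to make the transversal overtwisted, by means of McDuff's theorem. The compression then comes from the parametric $h$-principle of \cite{BEM}. For (D2) we lift Thurston's filling from codimension $n+1$ to its conormal sphere bundle, and we place the result near a small Legendrian sphere. This fills the hole of one nontrivial contactomorphism, and a commutator argument gives all the others that we need.

Section \ref{sec:prelim} relates $0$-shifted contact structures to foliations and states the results that we quote. Section \ref{sec:plugs} constructs the local modifications and settles (D2). Section \ref{sec:compression} settles (D1). In Section \ref{sec:wrinkles} we remove wrinkles, and Section \ref{sec:existence} contains the proof of the Main Theorem and some examples.

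Everything is smooth, and $q=2n+1\geq3$ throughout. As usual in foliation theory, the arrow space of a Lie groupoid need not be Hausdorff. We use \cite{Geiges} for basic Contact Geometry and \cite{EMbook} for the language of $h$-principles.

\section{$0$-Shifted Contact Structures and Haefliger Structures}\label{sec:prelim}

In this section we set up the existence problem and recall three $h$-principles.

\subsection{Transversely Contact Foliations}

A \emph{transversely contact foliation} of codimension $q$ is defined by submersions from the members of an open cover to contact $q$-manifolds, which differ locally by contactomorphisms.

\begin{prop}\label{prop:dictionary}
For a hyperplane distribution $K$ on a manifold $M$ of dimension $q+k$, the following are equivalent.
\begin{itemize}
\item[i)] $K$ is the pull-back of the contact structures under the submersions defining a transversely contact foliation of codimension $q$.
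\item[ii)] $R_K$ has constant rank $2n$.
\item[iii)] The projection $\theta\colon TM\to TM/K$ is a $0$-shifted contact structure over some Lie groupoid $G\rightrightarrows M$ whose Lie algebroid has rank $k$.
\end{itemize}
\end{prop}

\begin{proof}
The equivalence of i) and ii) is the Pfaff--Darboux theorem. By \cite[Section 4.5]{MTV}, a nowhere vanishing line bundle valued form $\theta$ with $s^*\theta=t^*\theta$ is a $0$-shifted contact structure if and only if the anchor is injective with image $\ker R_K$. Hence iii) implies ii). Given i), the holonomy groupoid of the foliation $\cF$ acts on $TM/T\cF$ and preserves $K/T\cF$. So it acts on $TM/K$, we have $s^*\theta=t^*\theta$, and iii) follows from the same criterion.
\end{proof}

From now on, \emph{foliation} means transversely contact foliation of codimension $q$, unless we say otherwise.

\subsection{Formal Structures}\label{sec:formal}

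A \emph{contact Haefliger structure} $\cH$ on $M$ is given by an open cover $\{U_i\}$, by smooth maps $f_i\colon U_i\to Y_i$ to contact $q$-manifolds (the \emph{charts}), and by a continuous cocycle of germs of contactomorphisms $\gamma_{ij}$ with $f_i=\gamma_{ij}\circ f_j$. Such data are taken up to the usual equivalence of cocycles \cite{Hae}. Contact Haefliger structures can be pulled back along any smooth map. The bundles $f_i^*TY_i$ glue to the \emph{normal bundle} $\nu(\cH)$, and the differentials $df_i$ glue to a map $d\cH\colon TM\to\nu(\cH)$.

A Haefliger structure with $d\cH$ surjective is the same as a foliation. It has no nontrivial automorphisms, because submersions are open. So there is no ambiguity in gluing along open sets where $d\cH$ is surjective.

\begin{definition}
A \emph{formal structure} on $M$ is a pair $(\cH,E)$, where $\cH$ is a contact Haefliger structure and $E\colon TM\to\nu(\cH)$ is an epimorphism. It is \emph{holonomic} on an open set if $E=d\cH$ there. A \emph{homotopy} of formal structures is a contact Haefliger structure on $M\times[0,1]$ with an epimorphism from the pull-back of $TM$ onto its normal bundle. The homotopy is \emph{supported} in a closed set $C$ if over $M\smallsetminus C$ it is pulled back from $M$. It is \emph{relative to} $A$ if it is supported in a closed set disjoint from $A$.
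\end{definition}

Holonomic formal structures are foliations. If $f\colon U\to Y$ is a chart, any compactly supported homotopy of the pair $(f,E|_U)$ defines a homotopy of formal structures on $M$.

\subsection{Three $h$-Principles}

Use coordinates $(y,z,x)\in\R^{q-1}\times\R\times\R^k$. For $0\leq i\leq k$ write $x=(x_-,x_+)\in\R^i\times\R^{k-i}$ and
\[
Q(x)=|x_+|^2-|x_-|^2 .
\]
The \emph{standard wrinkle} is the map
\begin{equation}\label{eq:wrinkle}
w(y,z,x)=\big(y,\ z^3+3(|y|^2-1)z+Q(x)\big),
\end{equation}
restricted to a neighborhood of the disk $D=\{|y|^2+z^2\leq1,\ x=0\}$. Its \emph{regularized differential} is obtained from $dw$ by adding $c\,dz$ to the last component, where $c$ is a compactly supported function which makes the coefficient of $dz$ positive on $\{x=0\}$.

A map $f$ is \emph{wrinkled} if it is a submersion outside finitely many pairwise disjoint open sets, on each of which it is equivalent to a standard wrinkle by changes of coordinates in source and target. Regularizing on each of these sets gives an epimorphism $d_Rf$.

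\begin{theo}[Eliashberg--Mishachev {\cite[Theorem 1.5A]{EM1}}]\label{theo:EM}
Let $f\colon M\to Y$ be a map to a $q$-manifold, and let $E\colon TM\to f^*TY$ be an epimorphism which equals $df$ outside a compact set. Then $(f,E)$ is homotopic, with compact support, to $(f',d_Rf')$ for a wrinkled map $f'$.
\end{theo}

\begin{theo}[Borman--Eliashberg--Murphy {\cite[Theorems 1.1 and 1.2]{BEM}}]\label{theo:BEM}
Let $T$ be a $q$-manifold and $\Omega\subseteq T$ a nonempty, connected, relatively compact open set. Let $\eta$ be an almost contact structure on $T$ which is contact near $T\smallsetminus\Omega$.
\begin{itemize}
\item[i)] $\eta$ is homotopic, with support in $\Omega$, to a contact structure with an overtwisted disk in $\Omega$.
\item[ii)] Suppose that $\eta$ is contact near a disk $\Delta\subseteq\Omega$, and that $\Delta$ is an overtwisted disk for $\eta$. Consider the contact structures, and the almost contact structures, which agree with $\eta$ near $(T\smallsetminus\Omega)\cup\Delta$. The inclusion of the first space in the second is a weak homotopy equivalence.
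\end{itemize}
\end{theo}

A \emph{formal even contact structure} on a $(q+1)$-manifold $N$ is a hyperplane distribution $K$ with a $TN/K$-valued $2$-form on $K$ of rank $2n$. It is \emph{genuine} where this form is the curvature of $K$.

\begin{theo}[McDuff \cite{McDuff}, see also \cite{EMbook}]\label{theo:McDuff}
A formal even contact structure which is genuine near a closed set is homotopic, relative to that set, to a genuine one.
\end{theo}

\section{Contact Plugs}\label{sec:plugs}

In this section we construct the local modifications of foliations that we need. Fix a contact $q$-manifold $(T,\xi)$. For any manifold $P$, the \emph{standard foliation} on $P\times T$ is the one defined by the projection onto $(T,\xi)$.

\subsection{Inserting a Plug}

\begin{definition}
A \emph{plug} over $\R^d$ is a foliation $\cP$ on $\R^d\times T$ such that, for some compact set $T_c\subseteq T$:
\begin{enumerate}
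\item[(P1)] $\cP$ is standard on $\R^d\times(T\smallsetminus T_c)$;
\item[(P2)] the $d$-plane field $T\cP$ is homotopic, with support in $[-1,1]^d\times T_c$, to a plane field which is everywhere transverse to the fibers $\{s\}\times T$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:insert}
Let $\cP$ be a plug which is standard over an open set $P_0\subseteq\R^d\smallsetminus[-1,1]^d$. Let $\Lambda$ be a manifold, $\Lambda_c\subseteq\Lambda$ a compact set, and $\varphi_\lambda\colon\Lambda\to\R^d$, $\lambda\in[0,1]$, a homotopy such that
\begin{itemize}
\item[a)] $\varphi_0$ is a submersion at every point of $\varphi_0^{-1}([-1,1]^d)$;
\item[b)] $\varphi_1(\Lambda)\subseteq P_0$, and $\varphi_\lambda(\Lambda\smallsetminus\Lambda_c)\subseteq P_0$ for all $\lambda$.
\end{itemize}
Then $(\varphi_0\times\id)^*\cP$ is a foliation on $\Lambda\times T$. As a formal structure, it is homotopic to the standard foliation with support in $\Lambda_c\times T_c$.
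\end{lemma}

\begin{proof}
Lift the homotopy of kernels in (P2) to a homotopy of epimorphisms $E_\sigma\colon T(\R^d\times T)\to\nu(\cP)$, $\sigma\in[0,1]$, with the same support and with $E_0=d\cP$. Every $E_\sigma$ restricts to an isomorphism on the tangent spaces to the fibers outside the cube, and $E_1$ does so everywhere.

By a), $E_\sigma\circ d(\varphi_0\times\id)$ is surjective for all $\sigma$. For $\sigma=0$ this says that the pull-back is a foliation. Follow this homotopy of epimorphisms by
\[
\lambda\longmapsto\big((\varphi_\lambda\times\id)^*\cP,\ E_1\circ d(\varphi_\lambda\times\id)\big).
\]
These are formal structures, by the property of $E_1$. They coincide with the standard foliation wherever $\varphi_\lambda\in P_0$, and also outside $\Lambda\times T_c$. The claim now follows from b).
\end{proof}

Suppose that a formal structure is holonomic and standard on an open set identified with $\Lambda\times T$. Replacing it there by $(\varphi_0\times\id)^*\cP$ will be called \emph{inserting $\cP$ along $\varphi_0$}. By the lemma, this does not change its homotopy class.

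\subsection{Overtwisting the Transversal}

\begin{prop}\label{prop:overtwist}
Let $T_0\subseteq T$ be a relatively compact open ball. There is a contact structure $\xi'$ on $T$ which has an overtwisted disk in $T_0$ and equals $\xi$ outside a compact subset of $T_0$. Moreover, there is a plug over $\R$, with $T_c\subseteq T_0$, which is standard for $s<-1$ and is defined by the projection onto $(T,\xi')$ for $s>1$.
\end{prop}

\begin{proof}
Theorem \ref{theo:BEM}.i) gives $\xi'$ and almost contact structures $\xi_s$, $s\in\R$. These agree with $\xi$ outside a compact set $T_c\subseteq T_0$, and they equal $\xi$ for $s\leq-1/2$ and $\xi'$ for $s\geq1/2$. Then $\R\partial_s\oplus\xi_s$ is a formal even contact structure on $\R\times T$ whose $2$-form has kernel $\R\partial_s$. It is genuine outside $[-1/2,1/2]\times T_c$.

Enlarge $T_c$ slightly. By Theorem \ref{theo:McDuff}, this structure is homotopic to a genuine one with support in $[-1,1]\times T_c$. By Proposition \ref{prop:dictionary} the latter defines a foliation. The kernels of the $2$-forms along the homotopy give (P2).
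\end{proof}

\subsection{Filling Holes}

Denote by $\Cont(T)$ the group of time-one maps of compactly supported contact isotopies of $T$.

\begin{definition}\label{def:filling}
A \emph{filling} of $G\in\Cont(T)$ is a plug over $\R^2$ which
\begin{itemize}
\item is standard over $P_0=\{|s_1|>1\}\cup\{s_2<-1\}$, and
\item is defined over $\{s_2>1\}$ by the submersion $(s,p)\mapsto G_{s_1}^{-1}(p)$, where $G_{s_1}$ is a compactly supported contact isotopy with $G_{s_1}=\id$ for $s_1\leq-1$ and $G_{s_1}=G$ for $s_1\geq1$.
\end{itemize}
We write $\Fill(T)$ for the set of elements admitting a filling.
\end{definition}

\begin{lemma}\label{lem:normal}
$\Fill(T)$ is a normal subgroup of $\Cont(T)$. If $T_1\subseteq T$ is open, extension by the identity maps $\Fill(T_1)$ to $\Fill(T)$.
\end{lemma}

\begin{proof}
The standard foliation fills the identity. Placing two fillings side by side in the $s_1$-direction and rescaling $s_1$ gives a filling of the product. The reflection $s_1\mapsto-s_1$ gives a filling of the inverse. For a contactomorphism $\psi$, applying $\id\times\psi$ to a filling of $G$ gives a filling of $\psi G\psi^{-1}$. The last statement follows from (P1).
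\end{proof}

\begin{prop}\label{prop:seed}
$\Fill(T)$ is nontrivial for every nonempty contact $q$-manifold $T$.
\end{prop}

\begin{proof}
\emph{Step 1: a filling with no transverse structure.} This step is a version of Thurston's construction \cite{Th74}. Let $Z=\R/\Z\times\R^n$, with coordinates $(\vartheta,y)$, and put $r=|s|$ for $s\in\R^2$. Choose the following data.
\begin{itemize}
\item Compactly supported functions $f,\beta\colon\R^n\to[0,1]$ with $f\not\equiv0$ and $\beta=1$ on $\supp f$.
\item Functions $\gamma(r),\varsigma(r)$ with values in $[0,1]$. The function $\gamma$ has compact support in $(0,1)$ and equals $1$ on $[\frac13,\frac23]$. The function $\varsigma$ equals $0$ for $r\leq\frac13$ and $1$ for $r\geq\frac23$.
\item A function $\kappa$ on $\R$ which equals $0$ on $(-\infty,-\frac12]$ and $1$ on $[\frac12,\infty)$.
\item A closed $1$-form $\eta$ on $\R^2\smallsetminus0$ which vanishes outside $\{|s_1|<1,\ s_2>0\}$ and equals $d\kappa(s_1)$ for $s_2>1$.
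\end{itemize}
For the last item, take $d\big(\kappa(s_1/\varpi(s_2))\big)$ on $\{s_2>0\}$ and extend by zero, where $0<\varpi\leq1$, $\varpi(s_2)=s_2$ near $0$, and $\varpi=1$ on $[1,\infty)$.

On $\R^2\times Z$ set $\mu=1-\beta(y)\gamma(r)$ and
\[
\omega=\mu\,\big(d\vartheta-f(y)\varsigma(r)\,\eta\big)+(1-\mu)\,dr .
\]
Near $r=0$ we have $\omega=d\vartheta$, so $\omega$ is smooth. The forms $\omega,dy_1,\dots,dy_n$ are pointwise independent. On each slice $y=\mathrm{const}$,
\[
\omega\wedge d\omega=-\mu^2f\varsigma'\,d\vartheta\wedge dr\wedge\eta=0,
\]
because $\mu=0$ wherever $f\varsigma'\neq0$. Hence these forms define an ordinary foliation $\cF$ of codimension $n+1$.

We have $\omega=d\vartheta$ over $P_0$, and also for $y\notin\supp\beta$. Over $\{s_2>1\}$ the foliation is defined by the submersion $(s,\vartheta,y)\mapsto\phi_{s_1}^{-1}(\vartheta,y)$, where
\[
\phi_{s_1}(\vartheta,y)=(\vartheta+\kappa(s_1)f(y),\,y).
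\]
Finally, the plane fields
\[
\tau_\sigma=\ker\big(\omega+\sigma(1-\mu)\,d\vartheta\big)\cap\ker dy,\qquad\sigma\in[0,1],
\]
join $T\cF$ to a field transverse to the fibers $\{s\}\times Z$. This homotopy is supported in the compact set $\{r\leq1,\ y\in\supp\beta\}$.

\emph{Step 2: the contact lift.} Let $N$ be the sphere bundle of the conormal bundle of $\cF$. If $\pi\colon U\to\R^{n+1}$ is a submersion defining $\cF$, then $N|_U=\pi^*S^*\R^{n+1}$ submerses onto the contact manifold $S^*\R^{n+1}$. Two such submersions differ locally by the contact lift of a diffeomorphism. So $N$ carries a transversely contact foliation $\cP$ of codimension $2n+1$.

Identify $N$ with $\R^2\times S^*Z$ by sending the frame $(\omega,dy)$ to the frame $(d\vartheta,dy)$. For $r>1$, and wherever $\omega=d\vartheta$, this identification is the restriction of covectors to the fibers. Hence $\cP$ is standard over $P_0$, and also outside the compact subset $\{y\in\supp\beta\}$ of $S^*Z$. Over $\{s_2>1\}$ it is defined by the inverse of the contact lift $G_{s_1}$ of $\phi_{s_1}$.

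The field $T\cP$ projects isomorphically onto $T\cF$. Extend it to a connection on the sphere bundle $N\to\R^2\times Z$. The horizontal lifts of the $\tau_\sigma$ then give (P2). So $\cP$ is a filling of $G_1$, and $G_1\neq\id$.

\emph{Step 3: moving it into $T$.} Since $n\geq1$, the manifold $Z$ embeds in $\R^{n+1}$. Hence $S^*Z$ is an open subset of $S^*\R^{n+1}$, which is contactomorphic to $J^1(S^n)$ by the hodograph transformation. Fiberwise scaling maps any relatively compact subset of $J^1(S^n)$ into any neighborhood of the zero section. Such a neighborhood embeds in $T$, as a neighborhood of a Legendrian sphere in a Darboux chart. So a neighborhood of $\{y\in\supp\beta\}$ in $S^*Z$ embeds in $T$, and we conclude by Lemma \ref{lem:normal}.
\end{proof}

The next proof is a standard commutator argument (compare \cite{Epstein}).

\begin{theo}\label{theo:fill}
Let $T$ be connected and let $T_1\subseteq T$ be a nonempty open set. Every $G\in\Cont(T)$ agrees outside $T_1$ with an element of $\Fill(T)$.
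\end{theo}

\begin{proof}
By a \emph{Darboux ball} we mean an open set contactomorphic to a round ball centered at the origin of standard $\R^{2n+1}$. The group $\Cont(T)$ acts transitively on $T$, and the contact dilations of a Darboux ball can be cut off. So any compact subset of a Darboux ball is mapped into any given nonempty open set by some element of $\Cont(T)$.

By Proposition \ref{prop:seed} there are $F\in\Fill(T)$ and a nonempty open set $V$ with $F(V)\cap V=\varnothing$. Let $G',G''\in\Cont(T)$ be supported in $V$. Then $[G',F]$ lies in $\Fill(T)$, and it is the product of $G'$ and an element supported in $F(V)$. Therefore
\[
[G',G'']=[[G',F],G'']\in\Fill(T).
\]
By conjugation, any two elements with compact support in a common Darboux ball commute modulo $\Fill(T)$.

Choose an open cover of $T$ such that any two members that intersect lie in a common Darboux ball. By the fragmentation lemma for contactomorphisms \cite{Banyaga,Rybicki}, $\Cont(T)$ is generated by elements with compact support in members of this cover. These generators commute modulo $\Fill(T)$, so $\Cont(T)/\Fill(T)$ is abelian. Each generator is conjugate, hence congruent, to an element supported in $T_1$. So $G$ is congruent to some $G_0$ supported in $T_1$, and $GG_0^{-1}$ is the required element.
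\end{proof}

\begin{rem}
For coorientable connected $T$, Rybicki's simplicity theorem \cite{Rybicki} and Proposition \ref{prop:seed} give $\Fill(T)=\Cont(T)$. We will not need this.
\end{rem}

\section{Compressing an Overtwisted Transversal}\label{sec:compression}

In this section we construct the contactomorphism used for regluing. Let $B_0,B\subseteq\R^{q-1}$ be concentric open balls with $\overline B_0\subseteq B$, and let $t_0<t_1<t_2<0$. Put
\[
T=B\times(t_0,0),\qquad K=\overline B_0\times[t_1,0),\qquad T'=B\times(t_2,0).
\]
Notice that $K$ is closed in $T$ but not compact. A compactly supported map has to fix the part of $K$ near $t=0$.

\begin{prop}\label{prop:compress}
Let $\xi$ be a contact structure on $T$ with an overtwisted disk $\Delta$ in $(B\smallsetminus\overline B_0)\times(t_2,0)$. Then there is $G\in\Fill(T)$ with $G(K)\subseteq T'$.
\end{prop}

\begin{proof}
By Theorem \ref{theo:fill}, applied with $T_1=T\smallsetminus K$, it suffices to find such a $G$ in $\Cont(T)$.

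Choose a compactly supported smooth isotopy $\psi_\lambda$ of $T$ which preserves the projection to $B$, is the identity near $\Delta$, and has $\psi_0=\id$ and $\psi_1(K)\subseteq T'$. Put $U=\psi_1^{-1}(T')$, an open neighborhood of $K$. Let $Z\subseteq T$ be a relatively compact product of a ball and an interval which contains $\Delta$ and the support of the isotopy. The four open sets
\[
(Z\cap U)\smallsetminus K,\qquad Z\smallsetminus K,\qquad Z\cap U,\qquad Z
\]
contain $\Delta$. They are connected, since each is the region between two graphs over a ball, possibly with $K$ removed, and every point can be moved vertically down to a neighborhood of the lower graph. We apply Theorem \ref{theo:BEM}.ii) to each of them in turn. All structures below equal $\xi$ near $\Delta$ and near $T\smallsetminus Z$.

Let $\eta_\lambda=\psi_\lambda^*\xi$. For a function $\rho\colon T\to[0,1]$, denote by $\eta_\rho$ the almost contact structure whose value at $p$ is that of $\eta_{\rho(p)}$. Choose $\beta\colon T\to[0,1]$ equal to $1$ near $K$ and to $0$ near $T\smallsetminus U$.

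\begin{enumerate}
\item The structure $\eta_{1-\beta}$ equals $\xi$ near $K$ and $\eta_1$ near $T\smallsetminus U$. So there is a homotopy $\mathfrak h$, supported in $(Z\cap U)\smallsetminus K$, from $\eta_{1-\beta}$ to a contact structure $\zeta$.
\item The path $\eta_{\lambda(1-\beta)}$ followed by $\mathfrak h$ joins $\xi$ to $\zeta$ and is supported in $Z\smallsetminus K$. Deform it, with fixed ends, to a path $\mathfrak a$ of contact structures supported in $Z\smallsetminus K$.
\item The reverse of $\mathfrak h$ followed by $\eta_{1-\beta+\lambda\beta}$ joins $\zeta$ to $\eta_1$ and is supported in $Z\cap U$. Deform it, with fixed ends, to a path $\mathfrak b$ of contact structures supported in $Z\cap U$.
\item Through almost contact structures, the concatenation $\mathfrak a\mathfrak b$ is homotopic to $(\eta_\lambda)$ with fixed ends. Indeed, $\mathfrak h$ cancels with its reverse, and the functions $\rho$ form a convex set. So the two paths are also homotopic through contact structures, with support in $Z$.
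\end{enumerate}

Gray's theorem lifts $\mathfrak a$ to an isotopy supported in $Z\smallsetminus K$, ending at a diffeomorphism $\chi_{\mathfrak a}$ with $(\chi_{\mathfrak a})_*\xi=\zeta$. Likewise it lifts $\mathfrak b$ to an isotopy supported in $Z\cap U$, ending at $\chi_{\mathfrak b}$ with $(\chi_{\mathfrak b})_*\zeta=\eta_1$. Then $G=\psi_1\chi_{\mathfrak b}\chi_{\mathfrak a}$ is a contactomorphism, and
\[
G(K)=\psi_1\chi_{\mathfrak b}(K)\subseteq\psi_1(U)=T'.
\]
By Gray's theorem with parameters, the map $\chi\mapsto\chi_*\xi$ has the homotopy lifting property. The paths $\mathfrak a\mathfrak b$ and $(\eta_\lambda)$ have lifts starting at the identity and ending at $\chi_{\mathfrak b}\chi_{\mathfrak a}$ and at $\psi_1^{-1}$, respectively. By (4), these two diffeomorphisms are joined by a path of diffeomorphisms supported in $Z$ which all take $\xi$ to $\eta_1$. Composing this path with $\psi_1$ shows that $G\in\Cont(T)$.
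\end{proof}

\section{Removing Wrinkles}\label{sec:wrinkles}

In this section we replace a wrinkle by a foliation. We first treat wrinkles that are shallow compared with their width in the $x$-directions, and then we cut a general wrinkle into shallow ones. Throughout, $k\geq1$ and $O\subseteq\R^{q-1}\times\R$ is an open set, with coordinates $(y,t)$, carrying an \emph{arbitrary} contact structure $\xi$.

\subsection{Regularized Differentials}

Let $u(y,z,x)$ be a function on an open set, such that the map $w_u=(y,u)$ takes values in $O$. We call $u$ \emph{tame} if $\partial_xu$ vanishes exactly on $\{x=0\}$ and the set $\{x=0,\ \partial_zu\leq0\}$ is compact.

A \emph{regularization} of a tame function $u$ is a formal structure
\[
\big(w_u,\ (dy,\ du+c\,dz)\big),
\]
where $c$ has compact support and $\partial_zu+c>0$ on $\{x=0\}$. The admissible functions $c$ form a convex set, and $c$ can be supported in any neighborhood of $\{x=0,\ \partial_zu\leq0\}$. If two tame functions are joined by a compactly supported homotopy of tame functions, a single $c$ works for the whole homotopy. So their regularizations are homotopic with compact support. If $\partial_zu>0$ on $\{x=0\}$, we can take $c=0$ and we get a foliation.

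We say that $u$ is \emph{removable} if its regularizations are homotopic, with compact support, to a foliation.

\subsection{Shallow Wrinkles}

\begin{prop}\label{prop:shallow}
Let $B\subseteq\R^{q-1}$ be an open ball, $I$ a bounded open interval, and $\ell>0$. Let $g$ be a smooth function on $\overline B\times\overline I$ such that
\begin{itemize}
\item $\partial_zg>0$ outside a compact subset of $B\times I$;
\item $|g(y,z)-g(y,z')|\leq\ell$ for all $y,z,z'$;
\item $O$ contains all the points $(y,g(y,z)+t)$ with $|t|\leq20\ell$.
\end{itemize}
Put $X=\{|x_-|^2<20\ell,\ |x_+|^2<20\ell\}$. Then the function $g+Q$ on $B\times I\times X$ is removable.
\end{prop}

\begin{proof}
Translate $z$ so that $0\in I$ and $\{\partial_zg\leq0\}$ lies in $\{z>0\}$. Replace the target coordinate $t$ by $t-g(y,0)$, and reparametrize $z$ near $0$, depending on $y$. We may then assume that, for some $0<a\leq\ell$ with $[-a,a]\subseteq I$,
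\[
g(y,z)=z\ \text{ for }|z|\leq a,\qquad |g|\leq\ell,\qquad O\supseteq B\times[-20\ell,20\ell].
\]
We may also assume that $\{\partial_zg\leq0\}$ lies in $B_0\times(a,z_1)$, and that the function $c$ of the regularization is supported over this set. Here $B_0$ is a concentric ball with $\overline B_0\subseteq B$, and $z_1\in I$. Fix $z_2\in I$ with $z_2>z_1$. We work in
\[
W=\{(y,z,x)\in B\times I\times X:\ z>-a\}.
\]

Let $\tilde g$ equal $z$ for all $z\leq a$, and equal $g$ for $z\geq a$. Consider the larger model
\[
\widetilde W=B\times(-\infty,\sup I)\times\R^k,\qquad\tilde w=(y,\tilde g+Q),
\]
and its compact subset
\[
C=\{y\in\overline B_0,\ \ -4\ell\leq z\leq z_2,\ \ |x_-|^2\leq6\ell,\ \ x_+=0\}.
\]
We first show that the singularities can be cancelled near $C$. We then modify the foliation on $W$ so that a neighborhood of $C$ embeds in $W$.

\medskip
\emph{Step 1: $\tilde g+Q$ is removable on every sufficiently small neighborhood of $C$.}

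Choose a function $\mathsf m(z)$ with $\mathsf m'>0$ and $|\mathsf m|<3\ell$, such that $\mathsf m<-2\ell$ for $z\leq z_1$ and $\mathsf m>2\ell$ for $z\geq z_2$. Let $\hat g$ be a regularized minimum of $\tilde g$ and $\mathsf m$. By this we mean a smooth function of the two arguments, with nonnegative partial derivatives adding up to $1$, which lies between $\min-\ell$ and $\min$, and equals $\min$ when the arguments differ by at least $\ell$.

For $0\leq z\leq z_1$ we have $\hat g=\mathsf m$, and for all other $z$ both arguments are increasing in $z$. So $\partial_z\hat g>0$ everywhere. Moreover $\hat g=\tilde g$ for $z\leq-4\ell$ and for $z\geq z_2$, and $0\leq\tilde g-\hat g\leq5\ell$.

Take $\beta\colon B\to[0,1]$ with compact support in $B_0$, equal to $1$ on the projection of $\{\partial_zg\leq0\}$. Put $h=\beta(y)(\tilde g-\hat g)$. Then $0\leq h\leq5\ell$ and $\partial_z(\tilde g-h)>0$.

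Let $\chi,\psi\colon[0,\infty)\to[0,1]$ be nonincreasing and equal to $1$ near $0$. We require that $\chi$ vanishes on $[6\ell,\infty)$, that $|\chi'|<1/(5\ell)$, and that $\psi$ has very small support. Put
\[
u_\lambda=\tilde g+Q-\lambda\,h(y,z)\,\chi(|x_-|^2)\,\psi(|x_+|^2).
\]
Then
\[
\partial_{x_-}u_\lambda=-2x_-(1+\lambda h\chi'\psi),\qquad
\partial_{x_+}u_\lambda=2x_+(1-\lambda h\chi\psi'),
\]
and both brackets are positive. This homotopy is supported as close to $C$ as we wish, and on its support $-15\ell\leq u_\lambda\leq2\ell$. So it is a homotopy of tame functions. On $\{x=0\}$ we have $\partial_zu_1=\partial_z(\tilde g-h)>0$, which proves the claim.

\medskip
\emph{Step 2: product coordinates below the level $t=0$.}

Set
\[
T=B\times(-12\ell,0),\qquad K=\overline B_0\times[-10\ell,0),\qquad T'=B\times(-a/2,0).
\]
For $p=(y,t)\in T$ and $(v,x_+)\in\R^i\times\R^{k-i}$, put
\begin{equation}\label{eq:coords}
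\varrho=|x_+|^2-t>0,\qquad x_-=\sqrt\varrho\,v,\qquad z=\varrho\,(|v|^2-1).
\end{equation}
Then $z+Q(x)=t$. These formulas identify $\R^k\times T$ with the open subset $\{-12\ell<z+Q<0\}$ of $B\times\R\times\R^k$. On the part where $z<a$, the map $\tilde w$ becomes the projection $(v,x_+,p)\mapsto p$.

Let $\kappa=a/(52\ell)$ and
\[
\Lambda=\{|v|^2<1+2\kappa,\ |x_+|^2<a/2\},\qquad \Sigma=\Lambda\cap\{|v|^2>1-2\kappa\}.
\]
On $\Lambda\times T$ we have $\varrho<13\ell$, hence $z<a/2$ and $|x_-|^2<20\ell$. On $\Sigma\times T$ we have $z>-a/2$. On $\Lambda\times T'$ we have $\varrho<a$, hence $z>-a$. Therefore
\begin{equation}\label{eq:boxes}
(\Sigma\times T)\cup(\Lambda\times T')\subseteq W\cap\{z<a/2\},
\end{equation}
and on this set our formal structure is the standard foliation. In words: $W$ contains the shell $\Sigma$ at all levels in $T$, but we only know that it contains the whole of $\Lambda$ at the levels in $T'$.

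\medskip
\emph{Step 3: two insertions.}

Choose an open ball $T_0$ with compact closure in $(B\smallsetminus\overline B_0)\times(-a/2,0)$. Let $\xi'$ and the plug over $\R$ be as in Proposition \ref{prop:overtwist}. The set
\[
\Lambda_1=\{|v|^2\leq1+\kappa,\ |x_+|^2\leq a/4\}
\]
is compact and convex in the open convex set $\Lambda$. So there is $\varphi_0\colon\Lambda\to[-2,2]$ which equals $2$ near $\Lambda_1$, equals $-2$ outside a compact set, and has no critical values in $[-1,1]$. Insert the plug in $\Lambda\times T'$ along $\varphi_0$. Lemma \ref{lem:insert} applies with $\varphi_\lambda=\varphi_0-4\lambda$. After this insertion, on the part of \eqref{eq:boxes} lying over a neighborhood of $\Lambda_1$, the foliation is defined by the projection onto $(T,\xi')$.

By Proposition \ref{prop:compress} there is $G\in\Fill(T,\xi')$ with $G(K)\subseteq T'$. Fix a filling of $G$, with isotopy $G_{s_1}$. Let
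\[
\Sigma_1=\{1<|v|^2<1+\kappa,\ |x_+|^2<a/4\}\subseteq\Sigma\cap\Lambda_1 .
\]
Choose nonincreasing functions $\tau_1,\tau_2\colon\R\to[-2,2]$, with no critical values in $[-1,1]$, such that
\begin{itemize}
\item $\tau_1=2$ near $(-\infty,1]$ and $\tau_1=-2$ near $[1+\kappa,\infty)$;
\item $\tau_2=2$ near $(-\infty,0]$ and $\tau_2=-2$ near $[a/4,\infty)$.
\end{itemize}
The maps
\[
\varphi_\lambda\colon\Sigma_1\to\R^2,\qquad\varphi_\lambda(v,x_+)=\big(\tau_1(|v|^2),\ \tau_2(|x_+|^2)-4\lambda\big),
\]
satisfy the hypotheses of Lemma \ref{lem:insert}, with $P_0$ as in Definition \ref{def:filling} and $\Lambda_c=\{|\tau_1|\leq1,\ \tau_2\geq-1\}$. Insert the filling in $\Sigma_1\times T$ along $\varphi_0$. (If $i=0$, then $\Sigma_1$ is empty and nothing is inserted.)

Denote by $(\cH',E')$ the resulting formal structure on $W$. It is homotopic to the original one with compact support. It is holonomic on $\{z<a\}$ and unchanged on $\{z>a/2\}$. Near each point of \eqref{eq:boxes} with $|v|^2\leq1+\kappa$ and $x_+=0$, it is defined by the submersion
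\begin{equation}\label{eq:newchart}
(v,x_+,p)\longmapsto G_{\tau_1(|v|^2)}^{-1}(p)\in(T,\xi').
\end{equation}
Indeed, on $\Sigma_1\times T$ this follows from Definition \ref{def:filling}, since $\tau_2=2$ near $0$. Near the remaining points, \eqref{eq:newchart} is either $p$ or $G^{-1}(p)$, and both maps define the standard foliation of $(T,\xi')$.

\medskip
\emph{Step 4: embedding a neighborhood of $C$.}

Define a diffeomorphism $e$ of $\widetilde W\cap\{|x_+|^2<a/4\}$ as follows. In the coordinates \eqref{eq:coords}, on the set where $p\in T$ and $|v|^2\leq1+\kappa$, put
\[
e(v,x_+,p)=\big(v,\ x_+,\ G_{\tau_1(|v|^2)}(p)\big).
\]
Elsewhere let $e$ be the identity. This map is smooth, because the isotopy has compact support in $T$ and $\tau_1=-2$ near $1+\kappa$. It is the identity on $\{z\geq a/2\}$.

We claim that $e(C)\subseteq W$, and that near $C$ the Haefliger structure $e^*\cH'$ is defined by $\tilde w$. Take a point of $C$. If $z\leq a/2$, its level $t=z-|x_-|^2$ is at least $-10\ell$, so either $t\geq0$ or $p\in K$. There are three cases.
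\begin{itemize}
\item Suppose that $z>a/2$, or $t\geq0$, or $p\in K$ and $|v|^2>1+\kappa$. Then $z\geq0$, so the point lies in $W$, and $e$ is the identity near it. The second insertion does not reach it. Neither does the first, which takes place over $T_0$, while $y\in\overline B_0$.
\item Suppose that $p\in K$ and $1<|v|^2\leq1+\kappa$. Then the image of the point lies in $\Sigma\times T$.
\item Suppose that $p\in K$ and $|v|\leq1$. Then the image is $(v,0,G(p))$. It lies in $\Lambda\times T'$, because $G(K)\subseteq T'$.
\end{itemize}
In the last two cases the image is in $W$ by \eqref{eq:boxes}. The composition of $e$ with \eqref{eq:newchart} is the projection to $T$, which is $\tilde w$, and $\xi'=\xi$ near $K$. This proves the claim.

Now shrink the support of $c$ into a small neighborhood of $\{x=0,\ \partial_zg\leq0\}\subseteq C$, where $e$ is the identity. Then $(\cH',E')$ is holonomic outside this neighborhood, and near $C$ its pull-back by $e$ is a regularization of $\tilde g+Q$. We transport the homotopy of Step 1 by $e$. It has compact support in $W$, and it ends at a foliation.
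\end{proof}

\subsection{General Wrinkles}

We now cut a wrinkle into shallow ones, in the spirit of the chopping procedure of \cite{EM1}.

\begin{theo}\label{theo:wrinkle}
Let $W$ be any open neighborhood of $D$ on which the standard wrinkle \eqref{eq:wrinkle} takes values in $O$. Then $w$, with its regularized differential, is homotopic with compact support in $W$ to a foliation.
\end{theo}

\begin{proof}
Put $g=z^3+3(|y|^2-1)z$ and $X_\varepsilon=\{|x_-|<\varepsilon,\ |x_+|<\varepsilon\}$. Choose an open ball $V\subseteq\R^q$ centered at the origin, of radius slightly greater than $1$, and $\varepsilon>0$. We require that $\overline V\times\overline X_\varepsilon\subseteq W$, and that $O$ contains the points $(y,g(y,z)+t)$ with $(y,z)\in\overline V$ and $|t|\leq2\varepsilon^2$. Choose $\gamma\geq0$, with compact support in $V$, such that $\partial_zg+\gamma>0$ on $\overline V$.

For small $\delta>0$, let $\{\pi_j\}_{j\in\Z}$ be a partition of unity on $\R$ with $\supp\pi_j\subseteq(j\delta-\delta,j\delta+\delta)$. Let $\Theta_j(z)$ be a smooth monotone function which equals $0$ for $z\leq j\delta-\delta/8$ and $1$ for $z\geq j\delta+\delta/8$. Put
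\begin{gather*}
b_j(y)=\int_\R\pi_j(z')\gamma(y,z')\,dz',\\
g'=g+\sum_j\Big(\int_{-\infty}^z\pi_j(z')\gamma(y,z')\,dz'-b_j(y)\Theta_j(z)\Big).
\end{gather*}
The $j$-th summand is supported in $\{|z-j\delta|<\delta\}$ and is bounded by $2\delta\max\gamma$. So $g'-g$ is $O(\delta)$, and for small $\delta$ it has compact support in $V$. Moreover
\[
\partial_zg'=\partial_zg+\gamma-\sum_jb_j\Theta_j'
\]
is positive outside the compact sets $\supp b_j\times[j\delta-\delta/8,\,j\delta+\delta/8]$.

For small $\delta$, each of these sets which is nonempty lies in a slab $B_j\times I_j$ with closure in $V$, where $B_j$ is an open ball and $I_j=(j\delta-\delta/4,\,j\delta+\delta/4)$. There are finitely many slabs and they are pairwise disjoint. On each of them the oscillation of $g'$ in $z$ is bounded by a number $\ell=O(\delta)$.

Let $\chi\colon\R^k\to[0,1]$ have compact support in $X_\varepsilon$ and equal $1$ on $X_{\varepsilon/2}$. On $\supp d\chi$ we have $|\partial_xQ|\geq\varepsilon$. Hence, for small $\delta$, the functions
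\[
g+\lambda\,\chi(x)(g'-g)+Q,\qquad\lambda\in[0,1],
\]
form a compactly supported homotopy of tame functions.

Take $\delta$ so small that also $20\ell\leq\varepsilon^2/4$ and $|g'-g|\leq\varepsilon^2$, and let $X$ be as in Proposition \ref{prop:shallow}. Then $X\subseteq X_{\varepsilon/2}$, so the final function equals $g'+Q$ on each set $B_j\times I_j\times X$. It has a regularization which is holonomic outside compact subsets of these disjoint sets. Proposition \ref{prop:shallow} applies to each of them.
\end{proof}

\section{The Existence Theorem}\label{sec:existence}

In this section we prove the Main Theorem and draw some consequences.

\subsection{Proof of the Main Theorem}

Let $(\cH,E)$ be a formal structure on $M$ which is holonomic near $A$. By Haefliger's graph construction \cite{Hae}, we can write $\cH=\sigma^*\cG$, where $\cG$ is a foliation on some manifold $N$ and $\sigma\colon M\to N$ is a smooth map.

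Triangulate $M$ so finely that $\sigma$ maps each simplex into the domain of a chart of $\cG$, and that $A$ lies in the interior of a subcomplex $A'$ near which $(\cH,E)$ is holonomic. Only finitely many simplices are not contained in $A'$.

Transversality to $\cG$ is an open differential relation on maps $M\to N$, invariant under diffeomorphisms of $M$, and $(\sigma,E)$ determines a formal solution. Such relations satisfy Gromov's $h$-principle near polyhedra of positive codimension, in its relative and $C^0$-dense form \cite[Section 7.2]{EMbook}. So, after a homotopy relative to $A'$, we may assume that $(\cH,E)$ is holonomic near the $(m-1)$-skeleton, and that each simplex is still mapped into the domain of a chart.

On the interior of each remaining $m$-simplex, the formal structure is now a map to a contact manifold together with an epimorphism, and it is holonomic outside a compact set. By Theorem \ref{theo:EM} it is homotopic, with compact support, to a wrinkled map with its regularized differential.

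The wrinkles have pairwise disjoint neighborhoods. For each of them, pull back the contact structure of the target to the standard coordinates \eqref{eq:wrinkle}, and apply Theorem \ref{theo:wrinkle} with $k=m-q\geq1$. The result is a foliation on $M$, and all the homotopies used are relative to $A$. \qed

\subsection{Consequences and Examples}

Let $\Gamma$ be the \'etale groupoid of germs of contactomorphisms of standard $\R^q$. Contact Haefliger structures are classified up to homotopy by maps to $B\Gamma$, and the normal bundle defines a map $B\Gamma\to BO(q)$ \cite{Hae}.

\begin{coroll}\label{cor:criterion}
Let $M$ be a closed manifold of dimension $q+k$, with $k\geq1$. The following are equivalent.
\begin{itemize}
\item[i)] $M$ is the base of a Lie groupoid, with Lie algebroid of rank $k$, carrying a nowhere vanishing $0$-shifted contact structure.
\item[ii)] $M$ carries a transversely contact foliation of codimension $q$.
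\item[iii)] The classifying map of $TM$ lifts, up to homotopy, along the Whitney sum map $B\Gamma\times BO(k)\to BO(q+k)$.
\end{itemize}
\end{coroll}

\begin{proof}
The first two conditions are equivalent by Proposition \ref{prop:dictionary}. The third says that $M$ has a formal structure, so it is equivalent to the second by the Main Theorem.
\end{proof}

Two foliations on a closed manifold $M$ are \emph{concordant} if there is a foliation on $M\times\R$ which is the pull-back of the first near $M\times(-\infty,0]$ and the pull-back of the second near $M\times[1,\infty)$.

\begin{coroll}
Two transversely contact foliations on a closed manifold which are homotopic as formal structures are concordant.
\end{coroll}

\begin{proof}
A homotopy gives a formal structure on $M\times\R$ which is holonomic near $A=M\times(\R\smallsetminus(0,1))$. Apply the Main Theorem.
\end{proof}

\begin{coroll}\label{cor:span}
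Let $M$ be a closed manifold with $2n+1$ pointwise independent vector fields, where $n\geq1$. Then $M$ carries a $1$-form $\alpha$ such that $\alpha\wedge(d\alpha)^n$ vanishes nowhere and $\alpha\wedge(d\alpha)^{n+1}=0$.
\end{coroll}

\begin{proof}
If $\dim M=q$, then $M$ is parallelizable and the claim follows from \cite{BEM}. Otherwise, a constant map to standard $\R^q$ defines a contact Haefliger structure with trivial normal bundle, and the vector fields give an epimorphism from $TM$ onto this bundle. The Main Theorem gives a foliation, hence a hyperplane distribution $K$. The line bundle $TM/K$ extends over the homotopy, so it is trivial and $K=\ker\alpha$ for a global $1$-form $\alpha$.
\end{proof}

\begin{example}[Parallelizable manifolds]
A closed parallelizable manifold of dimension $m$ carries Pfaff equations of every constant odd class $q$ with $3\leq q\leq m$. This applies to all compact Lie groups and to $S^7$. For $q<m$ more is true: the Main Theorem shows that every contact Haefliger structure with trivial normal bundle on such a manifold is homotopic to a foliation.
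\end{example}

\begin{example}[Spheres]
Write $m+1=2^{4b+c}\cdot(\text{odd})$ with $0\leq c\leq3$. For odd $q\geq3$ with $2q\leq m$, the sphere $S^m$ carries a transversely contact foliation of codimension $q$ if and only if
\[
q\leq 8b+2^c-1 .
\]
Indeed, by Adams' theorem \cite{Adams} the right-hand side is the maximal number of independent vector fields on $S^m$. So the condition is sufficient, by Corollary \ref{cor:span}. Conversely, a foliation of codimension $q$ gives a field of $q$-planes, and for $2q\leq m$ this implies the existence of $q$ independent vector fields \cite[Theorem 27.16]{Steenrod}. For instance, when $m\geq6$ the sphere $S^m$ is an atlas of a $3$-dimensional stack with a nowhere vanishing $0$-shifted contact structure if and only if $m\equiv3\bmod4$.
\end{example}

\begin{rem}
The Main Theorem is an existence and extension statement, like Thurston's theorem \cite{Th74}. We do not prove a parametric version. Nor do we compute the homotopy type of $B\Gamma$, which governs the passage from almost contact vector bundles to contact Haefliger structures.
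\end{rem}

\end{document}
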